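\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The direct orbit in the restricted three-body problem]{On the direct periodic orbit in the restricted three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1915 Birkhoff proved that, below the first critical energy, each primary of the planar circular restricted three-body problem is encircled by a retrograde periodic orbit. His argument does not yield a direct orbit, and his conjecture on global surfaces of section was meant as a tool for finding one.

We prove that for every mass ratio and every energy below the first critical value there is a symmetric periodic orbit without collisions which winds once around a given primary in the direct sense. It is joined to a circular Kepler orbit by an orbit cylinder. The proof rests on a priori estimates which exclude collisions and blue sky catastrophes. It needs neither a small parameter nor a computer.
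\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the \textit{planar circular restricted three-body problem} (PCR3BP) a massless \textit{satellite} is attracted by two primaries, the \textit{Earth} of mass $m=1-\mu$ and the \textit{Moon} of mass $\mu$, which revolve counterclockwise on circles. We use rotating coordinates $q=x+iy\in\C$ in which the Earth rests at $0$ and the Moon at $1$. With $r=|q|$ and $\rho=|q-1|$, the satellite obeys
\begin{equation}\label{eq}
\ddot q+2i\dot q=\nabla\Omega(q),\qquad
\Omega=m\Big(\frac{r^2}{2}+\frac1r\Big)+\mu\Big(\frac{\rho^2}{2}+\frac1\rho\Big).
\end{equation}
The energy $c=\frac12|\dot q|^2-\Omega$ is conserved. Up to an isometry of the plane and an additive constant, it is the Hamiltonian used in \cite{Kim}. If $c$ is less than the first critical value $c_1=c_1(\mu)$, the Hill's region has a bounded component $\mathcal K_c$ around the Earth. We allow all $\mu\in[0,1)$, so the Earth may be the lighter primary, and our results apply to both bodies. For $\mu=0$ we obtain the \textit{rotating Kepler problem}.

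On each energy level below $c_1(0)=-3/2$, the rotating Kepler problem has a retrograde and a direct circular orbit in $\mathcal K_c$. For general $\mu$ we call a periodic orbit in $\mathcal K_c$ \textit{direct} if it has no collisions and its winding number around the Earth equals $+1$. We call it \textit{symmetric} if $q(-t)=\overline{q(t)}$.

Birkhoff \cite{Birkhoff} found a retrograde orbit for all $\mu$ and all $c<c_1$ by a shooting argument, see also \cite{FvK}. The direct orbit, which is the one that models the motion of most large natural satellites, is harder to find. Perturbation theory provides it when $\mu$ is small in terms of $c$, or when $c$ is very negative \cite{Poincare,Birkhoff,Conley}. Joung and van Koert \cite{JvK} obtained nearly circular direct orbits for a wide range of parameters by validated numerics.

Birkhoff's own plan was to find the direct orbit as a fixed point on a disk-like global surface of section bounded by the retrograde orbit. Such disks were constructed in certain parameter ranges by Albers, Fish, Frauenfelder, Hofer and van Koert \cite{AFFHK}. Liu and Salom\~ao constructed them up to the critical energy for nearly equal masses \cite{LS1}, for Hill's lunar problem \cite{LS2} and for small mass ratio \cite{LS3}. A fixed point theorem, however, does not tell whether the resulting orbit avoids collisions, or in which sense it turns.

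Poincar\'e's approach is to continue Kepler orbits in the parameters. By an \textit{orbit cylinder} we mean a continuous one-parameter family of periodic orbits along which $\mu$, $c$ and the period vary continuously. The invariants of Cieliebak, Frauenfelder and van Koert \cite{CFK}, computed for Kepler and Euler orbits in \cite{KK,Kim}, are obstructions to the existence of orbit cylinders. The implicit function theorem only produces short cylinders. A longer one might run into a collision, or its period might become unbounded, which is known as a \textit{blue sky catastrophe}. This leads to the question: \textit{Can the direct circular orbit be continued, through direct orbits, to every mass ratio and every energy below the first critical value?} We show that it can.

\medskip\noindent
\textbf{Theorem A.} \textit{For every $\mu\in(0,1)$ and every $c<c_1(\mu)$, the PCR3BP has a symmetric direct periodic orbit of energy $c$ in $\mathcal K_c$. It is joined to a direct circular orbit of the rotating Kepler problem by an orbit cylinder, all of whose members are symmetric direct orbits of energy below the first critical value.}

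\medskip
One of the estimates behind this result needs no symmetry and holds for every winding number. It applies in particular to those torus-type orbits $T_{k,l}$ of \cite{KK,Kim} which revolve in the same sense as the primaries.

\medskip\noindent
\textbf{Theorem B.} \textit{Consider an orbit cylinder of collision-free orbits in $\mathcal K_c$, $c<c_1(\mu)$, which starts at an orbit of the rotating Kepler problem with positive angular momentum and winding number $w$. Then the period of each member satisfies}
\[
T\le 2\pi w\Big(20+\frac{30}{\sqrt{c_1(\mu)-c}}\Big).
\]
\textit{In particular, no blue sky catastrophe occurs unless the energy approaches the first critical value.}

\medskip\noindent
\textit{Remark.} Theorem A does not assert that the orbit is a simple closed curve, and we leave open whether a simple one always exists. Direct orbits in our sense can have loops. For instance, for $\mu=0$ and $c$ close to $-3/2$, the prograde ellipses of period $\pi$ give direct orbits whose polar angle decreases near the apocenter. What we do obtain is that the argument of $\dot q+\frac72iq$ increases strictly and makes exactly one turn. We also do not exclude birth-death bifurcations, so $\mu$ and $c$ need not be monotone along the cylinder.

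\medskip\noindent
\textit{Remark.} The proof works in the class of orbits whose polar angle satisfies $\dot\theta>-2$. In Section \ref{secadm} we show that a family of periodic orbits can leave this class only through a collision, that the winding number bounds the period, and that symmetric orbits of winding number one cannot degenerate to ejection orbits. A degree argument then finishes the proof. Two classical ideas enter the treatment of ejection orbits: Birkhoff's use of the quantities $\dot x-2y$ and $\dot y+2x$, and Hamilton's hodograph integral of the Kepler problem.

\section{The bounded Hill's region}

In this section we fix notation and collect the inequalities for $\Omega$ on which everything else depends.

\subsection{Notation}
Write $q=re^{i\theta}$ and $a\wedge b=\operatorname{Im}(\bar ab)$. For $0<r<1$ we have
\begin{equation}\label{legendre}
\Omega=\frac mr+\frac{r^2}2+R+\frac{3\mu}2,\qquad
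R=\mu\Big(\frac1\rho-1-x\Big)=\mu\sum_{n\ge2}r^nP_n(\cos\theta),
\end{equation}
where the $P_n$ are the Legendre polynomials. Moreover,
\[
\nabla\Omega=F-Sq,\qquad F:=\mu\Big(\frac1{\rho^3}-1\Big),\qquad S:=\frac m{r^3}+\frac\mu{\rho^3}-1,
\]
so that $\Omega_\theta=-Fy$. Let $L:=r^2(\dot\theta+1)$ be the angular momentum about the Earth. Then \eqref{eq} reads
\begin{equation}\label{polar}
\ddot r=\Omega_r+r\dot\theta(\dot\theta+2),\qquad \dot L=-Fy.
\end{equation}

Let $U(r)$ and $R_0(r)=\mu r^2/(1-r)$ be the restrictions of $\Omega$ and $R$ to the segment between the primaries. The function $U$ is strictly convex. Its minimum is attained at the first Lagrange point $r=d$, and $c_1=-U(d)$. For $\mu=0$ we have $d=1$, and all terms carrying a factor $\mu$ are absent. For $0<r\le d$ we define
\[
g:=-\frac{U'}r,\qquad V:=\sqrt{2\big(U(r)-U(d)\big)},\qquad
\Phi:=\frac\mu{1-r}+\frac\mu{(1-r)^2}+\frac\mu{(1-r)^3}.
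\]
The function $\Phi$ is nondecreasing and $\Phi\ge3\mu$. On the segment we have $F=\Phi r$ and hence $S=g+\Phi$. This gives
\begin{equation}\label{axis}
U''=3+2g+2\Phi,\qquad \frac m{r^3}=1+g+\frac{R_0'}r .
\end{equation}

\subsection{Estimates for the effective potential}
The bounds on $\Omega$ and $\Omega_r$ in the next lemma are known from \cite{AFKP}. We include a short proof.

\begin{Lemma}\label{basic}
The following hold for $0<r<d$.
\begin{enumerate}
\item[(i)] The function $D:=(U-\Omega)/r^2$ satisfies $D\ge0$ and $\partial_rD\ge0$.
\item[(ii)] $\Omega_r\le-gr<0$ and $|F\sin\theta|\le\frac23\Phi r$.
\item[(iii)] $-3\mu r\le F\le\Phi r$ and $S>0$. In particular, $|F|\le\Phi r$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{legendre} we have $D=\mu\sum_{n\ge2}r^{n-2}(1-P_n(\cos\theta))$, which gives (i).

The Hessian of $R$ has norm $2\mu/\rho^3\le2\mu/(1-r)^3$, and $\nabla R(0)=0$. Integrating along a ray we obtain
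\[
|\nabla R|\le R_0'(r)=\Big(\frac\mu{1-r}+\frac\mu{(1-r)^2}\Big)r\le\frac23\Phi r.
\]
The radial and angular components of $\nabla R$ yield (ii).

The bounds on $F$ follow from $1-r\le\rho\le1+r$. Finally, $S>0$ because $m/r^3>1$ by \eqref{axis}.
\end{proof}

Let $c<c_1$. By (i) we have $\Omega+c<0$ on the circle $r=d$, and by (ii) the Earth component is
\[
\mathcal K_c=\{\,0<r<d,\ \Omega+c\ge0\,\}.
\]
\textit{From now on, all solutions have energy $c<c_1$ and lie in $\mathcal K_c$.} They satisfy
\begin{equation}\label{speed}
V^2=|\dot q|^2+2r^2D+2(c_1-c),
\end{equation}
and in particular $|\dot q|<V$. The following lemma compares the attraction of the Earth with this bound on the speed, uniformly in the mass ratio.

\begin{Lemma}\label{key}
Define $\Gamma>0$ by $\Gamma^2=3(m^2/2)^{1/3}$. For $0<r<d$ we have
\[
\text{\rm(i)}\ \ \Phi\le7,\qquad
\text{\rm(ii)}\ \ gr\ge\sqrt{3+2\Phi}\;V,\qquad
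\text{\rm(iii)}\ \ gr^2\ge\Gamma V.
\]
\end{Lemma}

\begin{proof}
(i) We may assume that $\mu>0$. Put $e=1-d$ and $p=de\le1/4$. The equation $U'(d)=0$ is equivalent to $me^3(1+d+d^2)=\mu d^3(1+e+e^2)$. Since
\[
d^3(1+e+e^2)+e^3(1+d+d^2)=1-2p-p^2
\]
and $m+\mu=1$, we obtain
\[
\frac m{d^3}+\frac\mu{e^3}=\frac{(1+e+e^2)+(1+d+d^2)}{1-2p-p^2}=\frac{4-2p}{1-2p-p^2}\le8.
\]
The last inequality amounts to $(1-4p)(2+p)\ge0$. As $g(d)=0$, it follows that $\Phi\le\Phi(d)=S(d)\le7$.

(ii) By \eqref{axis} we have $U''\ge3+2\Phi(r)$ on $[r,d]$. Hence
\[
U'(r)^2=2\int_r^d|U'|\,U''\,ds\ge(3+2\Phi(r))V^2.
\]

(iii) Since $R_0',R_0''\ge0$, the inequality of arithmetic and geometric means gives
\[
s^2U''(s)+sU'(s)\ge\frac m{2s}+\frac m{2s}+2s^2\ge\Gamma^2.
\]
Therefore $r^2U'(r)^2=2\int_r^d|U'|\,(s^2U''+sU')\,ds\ge\Gamma^2V^2$.
\end{proof}

We note for later use that $\Phi\le7$ implies
\begin{equation}\label{phi}
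\Phi<2\sqrt{3+2\Phi}.
\end{equation}
We conclude this subsection with an estimate for the horizontal force.

\begin{Lemma}\label{horizontal}
Let $0<r<d$, $\eps=\pm1$ and $X:=\eps x\ge0$. If $\eps=-1$, assume in addition that $y^2\le2rX$. Then $\eps\Omega_x\le-gX$.
\end{Lemma}

\begin{proof}
By \eqref{legendre} and \eqref{axis} we have to show that $\eps R_x\le R_0'X/r$, where $R_x=\mu\big((1-x)\rho^{-3}-1\big)$.

\textit{Case 1. $\eps=1$.} For fixed $r$, the function
\[
(1-x)\rho^{-3}=\tfrac12\rho^{-1}+\tfrac12(1-r^2)\rho^{-3}
\]
is convex in $\rho^2=1+r^2-2r\cos\theta$. So $R_x$ is convex in $\cos\theta$. It is nonpositive at $\cos\theta=0$ and equals $R_0'$ at $\cos\theta=1$. Thus $R_x\le R_0'\cos\theta$.

\textit{Case 2. $\eps=-1$.} Here $\rho^2=(1+X)^2+y^2$, and so
\[
(1+X)\rho^{-3}\ge(1+X)^{-2}-\tfrac32y^2\ge1-2X-3rX.
\]
It follows that $-R_x\le\mu(2+3r)X\le R_0'X/r$.
\end{proof}

\subsection{Collisions}\label{secLC}
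We recall the Levi-Civita regularization, see \cite{FvK}. Put $q=\zeta^2$ and $dt=|\zeta|^2ds$, and denote $d/ds$ by a prime. Then $\dot q=2\zeta'/\bar\zeta$, and on the level $c$ equation \eqref{eq} becomes
\begin{equation}\label{LC}
\zeta''+2i|\zeta|^2\zeta'=\tfrac14\nabla W,\qquad 2|\zeta'|^2=W,\qquad W(\zeta):=|\zeta|^2\big(\Omega(\zeta^2)+c\big).
\end{equation}
The function $W$ is smooth at the origin, with $W(0)=m>0$. Hence the regularized energy level over $\mathcal K_c$ is compact, and the zeros of $\zeta$ are simple. For a solution which leaves a collision at $t=0$ we deduce that
\begin{equation}\label{eject}
\dot r>0,\qquad \dot r=O(t^{-1/3}),\qquad L\to0\qquad\text{as }t\downarrow0.
\end{equation}

\section{Admissible orbits}\label{secadm}

\begin{Definition}\rm
A collision-free solution is called \textit{admissible} if the function $K:=r^2(\dot\theta+2)=L+r^2$ is nonnegative along it.
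\end{Definition}

Every orbit of the rotating Kepler problem with $L>0$ is admissible. In this section we prove three properties of admissible solutions.

\subsection{A barrier}

\begin{Proposition}\label{barrier}
If $K=\dot K=0$ at a point of a collision-free solution, then $\ddot K<0$ at that point. Consequently, every admissible periodic orbit satisfies $\dot\theta>-2$.
\end{Proposition}

\begin{proof}
By \eqref{polar} we have $\dot K=-Fy+2r\dot r$. At the given point we therefore have
\[
\dot\theta=-2,\qquad \dot r=\tfrac12F\sin\theta,\qquad \ddot r=\Omega_r,
\]
and hence $\dot y=\dot r\sin\theta-2x$ and $\rho\dot\rho=\dot r(r-\cos\theta)-2y$. Using $\dot F=-3\mu\rho^{-4}\dot\rho$ we compute
\begin{align*}
\ddot K&=-\dot Fy-F\dot y+2\dot r^2+2r\ddot r\\
&=\frac{3\mu y^2}{\rho^5}\Big(\frac{F(r-\cos\theta)}{2r}-2\Big)+2Fx+2r\Omega_r.
\end{align*}

The bracket is negative. Indeed, if $F<0$, then $\cos\theta<r/2$ and $F(r-\cos\theta)<0$. If $F>0$, then $\cos\theta>r/2$ and $F\le7$, so that $F(r-\cos\theta)<7r/2$. By Lemma \ref{basic} we obtain $\ddot K\le2r^2(\Phi-g)$.

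Since $V>|\dot q|\ge2r$, Lemma \ref{key}(ii) and \eqref{phi} give $g>2\sqrt{3+2\Phi}>\Phi$. Thus $\ddot K<0$. The last assertion follows because a zero of $K$ on an admissible periodic orbit would be a minimum.
\end{proof}

\subsection{A monotone angle}
The polar angle of an admissible solution need not be monotone. We replace it by the argument $\alpha$ of
\[
z:=\dot q+\tfrac72iq=(\dot r+iu)e^{i\theta},\qquad u:=r\big(\dot\theta+\tfrac72\big)\ge\tfrac32r.
\]
Since $u>0$, we can normalize $\alpha$ by
\begin{equation}\label{alpha}
0<\alpha-\theta<\pi.
\end{equation}

\begin{Proposition}\label{angle}
Along every admissible solution we have
\[
\dot\alpha\ge\frac1\Theta,\qquad\text{where}\quad\Theta:=20+\frac{30}{\sqrt{c_1-c}}.
\]
\end{Proposition}

\begin{proof}
From $\dot z=\nabla\Omega+\frac32i\dot q$ we get
\[
(\dot r^2+u^2)\,\dot\alpha=z\wedge\dot z=\tfrac32\dot r^2-\dot rF\sin\theta+u\big(-\Omega_r+\tfrac32r\dot\theta\big).
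\]
Note that $(\frac{19}{20})^2(3+2\Phi)\ge\frac94+\frac95\Phi$. Lemma \ref{key}(ii) and the Cauchy--Schwarz inequality thus give
\[
\tfrac{19}{20}gr\ge\sqrt{\tfrac94+\tfrac95\Phi}\;|\dot q|\ge\tfrac32r|\dot\theta|+\sqrt{\tfrac95\Phi}\;|\dot r|.
\]
Together with Lemma \ref{basic}(ii) and $u\ge\frac32r$, this implies
\[
z\wedge\dot z\ge\tfrac32\dot r^2+\tfrac1{20}ugr+r|\dot r|\Big(\tfrac32\sqrt{\tfrac95\Phi}-\tfrac23\Phi\Big).
\]
The last term is nonnegative since $\Phi\le7$. Moreover, $u\le V+\frac72r\le(g+\frac72)r$. Hence
\[
\dot\alpha\ge\min\Big\{\frac32,\ \frac{gr}{20u}\Big\}\ge\frac1{20+70/g}.
\]
Finally, $g\ge gr\ge\sqrt3\,V\ge\sqrt{6(c_1-c)}$ by \eqref{speed}, and $70/\sqrt6<30$.
\end{proof}

\subsection{Ejection along the axis}
The next proposition is the heart of the proof. It says that an admissible solution which is ejected along the line of the primaries is moving towards the Earth when it first returns to that line.

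\begin{Proposition}\label{ejection}
Let $q$ be an admissible solution on $(0,t_*]$ such that $r\to0$ and $q/r\to\eps\in\{\pm1\}$ as $t\downarrow0$. Then $y\ne0$ for small $t>0$. If $t_*$ is the first positive zero of $y$, then $\eps\dot x(t_*)<0$.
\end{Proposition}

\begin{proof}
Write
\[
\eps q=X-i\eta=re^{-i\phi},\qquad \phi(0)=0,\qquad \psi:=\dot\phi=-\dot\theta.
\]
Then $L=r^2(1-\psi)$, admissibility means that $\psi\le2$, and \eqref{polar} becomes
\begin{equation}\label{hat}
\ddot r=\Omega_r-r\psi(2-\psi),\qquad \dot L=\eps F\eta,\qquad
\dot\psi=\frac{2\dot r}r(1-\psi)-\frac{\eps F\eta}{r^2}.
\end{equation}
We have $|\dot L|\le7r^2$. By \eqref{eject} it follows that $|L|\le7r^2t$ for small $t$. Hence $\psi=1+O(t)$ and $\phi=t+O(t^2)$. In particular, $\eta>0$ for small $t>0$, which proves the first assertion. We also see that $\dot\eta\to0$ as $t\downarrow0$.

Now let $t_*$ be the first positive zero of $\eta$. We introduce Birkhoff's quantities
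\[
N:=\dot X+2\eta=\dot r\cos\phi+r(2-\psi)\sin\phi,\qquad P:=2X-\dot\eta.
\]
They satisfy
\begin{equation}\label{NP}
\dot N=\eps\Omega_x,\qquad \dot P=S\eta,\qquad XP+\eta N=K\ge0.
\end{equation}
Since $P\to0$ as $t\downarrow0$, we have $P>0$ on $(0,t_*]$. By \eqref{NP} this forces $X(t_*)>0$, that is, $\phi(t_*)=0$. We argue by contradiction and assume that
\begin{equation}\label{contra}
\eps\dot x(t_*)=\dot r(t_*)=N(t_*)\ge0.
\end{equation}

Let $\phi_0:=\arcsin\frac9{10}$. Then $2\cos\phi_0>0.87>\sin^2\phi_0$. Recall that $F\ge0$ where $\rho\le1$ and $F\le0$ where $\rho\ge1$. Thus Lemmas \ref{basic}(iii) and \ref{horizontal} show that
\begin{equation}\label{sector}
0\le\eps F\le\Phi r\quad\text{and}\quad\dot N\le-gr\cos\phi
\qquad\text{if }0\le\phi\le\phi_0,\ r\le\tfrac45.
\end{equation}
We will show that the orbit stays in this sector until its first pericenter, and then that a pericenter in the sector is impossible.

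\medskip
\textit{Claim 1. If $\phi\le\phi_0$ on $(0,t']$, then $N(t')\ge0$.}

Suppose that $N(t')<0$. By \eqref{contra}, $N$ has a first zero $t''$ in $(t',t_*]$. By \eqref{NP} we have $X>0$ on $[t',t'')$. If $\eps=1$, then Lemma \ref{horizontal} shows that $N$ decreases on this interval, which is absurd.

Let $\eps=-1$. On $(0,t'']$ we have $X\ge0$, and hence $0\le\eps F\le3\mu r$. Therefore $L\ge0$ and $K\ge r^2$ there. The vector $N+iP=\eps(\dot q+2iq)$ has derivative $\eps\nabla\Omega$. Hence at $t''$ we find
\[
-P\dot N=N\dot P-P\dot N=-\dot rF\sin\theta-\frac Kr\,\Omega_r>rV\big(\sqrt{3+2\Phi}-3\mu\big)\ge0,
\]
where we used Lemma \ref{key}(ii) and $3+2\Phi\ge3+6\mu>9\mu^2$. (If $\mu=0$, the first inequality may be an equality, but the second is strict.) Thus $\dot N(t'')<0$, which contradicts the choice of $t''$. This proves the claim.

\medskip
Let $t_a\le t_*$ be maximal such that
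\[
\dot r>0,\qquad\psi>0,\qquad\phi<\phi_0,\qquad r<\tfrac45\qquad\text{on }(0,t_a).
\]
We mark values at the time $t_a$ by the subscript $a$.

\medskip
\textit{Claim 2. We have $r_a<\frac34$, $\Gamma\ge2.15\,r_a$, $g_a\ge2.15$ and $g_a^2\ge3+2\Phi_a$.}

On $(0,t_a)$ we have $L\ge0$ by \eqref{hat} and \eqref{sector}, and so $0<\psi\le1$. Since $\partial_\phi D=\eps F\eta/r^2$, Lemma \ref{basic}(i) gives
\[
\frac d{dt}\Big(\frac{\psi^2}2+D\Big)=\frac{2\dot r}r\,\psi(1-\psi)+\dot r\,\partial_rD\ge0.
\]
Hence $\psi^2+2D\ge1$, and \eqref{speed} yields $V_a\ge r_a$. By Lemma \ref{key}(ii) we obtain $g_a^2\ge3+2\Phi_a$.

Now \eqref{axis} gives $m/r_a^3\ge1+\sqrt3$. It follows that $r_a<\frac34$ and
\[
\Gamma^2/r_a^2\ge3\big(2+\sqrt3\big)^{1/3}>4.65>2.15^2.
\]
Finally, $g_a\ge\Gamma/r_a$ by Lemma \ref{key}(iii). This proves the claim.

\medskip
\textit{Claim 3. We have $0<\psi_a\le1$ and $0<\sin\phi_a<\frac35$. Moreover, $t_a<t_*$ and $\dot r_a=0$.}

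Suppose that $\psi(2-\psi)\ge b$ on $(0,t_a)$ for a constant $b\in[0,1]$. This is true for $b=0$. By \eqref{hat} we have $\ddot r\le-(g+b)r$. The function
\[
(g+b)r^3=m-(1-b)r^3-r^2R_0'
\]
is nonincreasing in $r$, and so $\ddot r\le-(g_a+b)r_a^3/r^2$. Since $\dot r_a\ge0$, we obtain $\dot r^2\ge2(g_a+b)r_a^3(1/r-1/r_a)$. Integrating $dr/\dot r$ over $(0,r_a)$ gives
\begin{equation}\label{time}
t_a^2\le\frac{\pi^2}{8(g_a+b)}.
\end{equation}
By Claim 2 and \eqref{phi} we have $\Phi_a<2g_a$. Hence \eqref{time} with $b=0$ shows that $\sqrt{\Phi_a}\,t_a<\pi/2$.

Next, \eqref{hat} and \eqref{sector} give $\dot\psi\ge-\Phi_a\phi$ on $(0,t_a)$. The curve $\psi+i\sqrt{\Phi_a}\,\phi$ starts at $1$ and lies in the first quadrant. The inequality for $\dot\psi$ implies that its modulus is nondecreasing and that its argument grows at a rate of at most $\sqrt{\Phi_a}$. Therefore, on $(0,t_a]$ we have
\[
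\psi\ge\cos\big(\sqrt{\Phi_a}\,t_a\big)>0,\qquad
1-\psi\le\frac{\Phi_at_a^2}2\le\delta:=\frac{\pi^2}{16}\cdot\frac{g_a^2-3}{2g_a}.
\]

We can now choose $b$ such that $g_a+b\ge3$. If $g_a\ge3$, we take $b=0$. Otherwise $\delta<1$, and we take $b=1-\delta^2$. We have to check that $\delta^2\le g_a-2$. Since $\delta$ increases with $g_a$, this follows from
\[
\delta^2<0.13\ \text{ if }\ 2.15\le g_a\le2.4,\qquad
\delta^2<0.39\ \text{ if }\ 2.4\le g_a\le3.
\]
By \eqref{time} we conclude that $0<\phi_a\le t_a\le\pi/\sqrt{24}<0.642<\arcsin\frac35$.

In particular, $t_a<t_*$. Of the four inequalities defining $t_a$, the last three still hold at $t_a$. Hence $\dot r_a=0$, which proves the claim.

\medskip
By \eqref{hat} we have $\ddot r_a<0$. In view of \eqref{contra}, there is a first zero $t_p\in(t_a,t_*]$ of $\dot r$, and $\dot r<0$ on $(t_a,t_p)$.

\medskip
\textit{Claim 4. We have $\phi<\phi_0$ on $[t_a,t_p]$.}

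Let $t\in[t_a,t_p]$ be such that $\phi\le\phi_0$ on $[t_a,t]$. On this interval $L$ is nonnegative and nondecreasing, while $r$ decreases. Hence $\psi=1-L/r^2\le\psi_a$. Since $U$ is convex, we also have $gr\ge g_ar_a$. Thus \eqref{sector} gives
\[
\dot N\le-g_ar_a\cos\phi\le-\frac{g_ar_a}{\psi_a}\,\frac d{dt}\sin\phi.
\]
We integrate this, using $N_a=r_a(2-\psi_a)\sin\phi_a$ and $N(t)\ge0$ from Claim 1. The result is
\[
\sin\phi(t)\le\Big(1+\frac{\psi_a(2-\psi_a)}{g_a}\Big)\sin\phi_a<\frac32\cdot\frac35=\sin\phi_0.
\]
The claim follows by continuity.

\medskip
We finally consider the function
\[
E:=N-\Gamma\sin\phi=\dot r\cos\phi+\big(r(2-\psi)-\Gamma\big)\sin\phi,
\]
which imitates a component of Hamilton's integral of the Kepler problem. Lemma \ref{key}(iii) and $r|\psi|<V$ give $gr>\Gamma|\psi|$. By Claim 4 and \eqref{sector} we therefore have
\[
\dot E\le(-gr+\Gamma|\psi|)\cos\phi\le0\qquad\text{on }[t_a,t_p].
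\]
Since $r_a(2-\psi_a)<2r_a<\Gamma$, we have $E(t_a)<0$, and hence $E(t_p)<0$.

On the other hand, $\ddot r(t_p)\ge0$. At $t_p$ equation \eqref{hat} thus gives
\[
-r\psi(2-\psi)\ge gr>\Gamma|\psi|.
\]
As $\psi\le2$, this forces $\psi<0$ and $r(2-\psi)>\Gamma$. Since $\dot r(t_p)=0$ and $\sin\phi(t_p)\ge0$, we obtain $E(t_p)\ge0$. This contradiction completes the proof of the proposition.
\end{proof}

\section{Main argument}

In this section we prove the two theorems of the introduction.

\subsection{The period bound}

\begin{proof}[Proof of Theorem B]
The minimum of $\dot\theta$ varies continuously along the cylinder. On the initial orbit it is greater than $-1$, and by Proposition \ref{barrier} it never equals $-2$. Hence all members are admissible. They have winding number $w$ because no collision occurs. By \eqref{alpha}, the angle $\alpha$ increases by $2\pi w$ over one period. Proposition \ref{angle} now gives $T\le2\pi w\Theta$.
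\end{proof}

\subsection{Compactness}
Let $\mathcal P=\{(\mu,c):0\le\mu<1,\ c<c_1(\mu)\}$.

\begin{Definition}\rm
A \textit{direct half-orbit} is a collision-free solution $q:[0,\tau]\to\mathcal K_c$ such that
\[
\theta(0)=0,\qquad\theta(\tau)=\pi,\qquad\dot r(0)=\dot r(\tau)=0,\qquad\dot\theta>-2.
\]
\end{Definition}

If $q(t)$ solves \eqref{eq}, then so does $\overline{q(-t)}$. Therefore a direct half-orbit extends to a symmetric direct periodic orbit of period $2\tau$.

\begin{Proposition}\label{compact}
Every sequence of direct half-orbits whose parameters converge in $\mathcal P$ has a subsequence which converges to a direct half-orbit.
\end{Proposition}

\begin{proof}
Denote the half-orbits by $q_n:[0,\tau_n]\to\C$. Along each of them the angle $\alpha_n$ increases from $\pi/2$ to $3\pi/2$. By Proposition \ref{angle}, the times $\tau_n$ are bounded.

Let $\zeta_n:[0,\sigma_n]\to\C$ be their Levi-Civita lifts. The regularized energy levels lie in a common compact set, and no solution of \eqref{LC} rests at the origin. Hence the integral of $|\zeta_n|^2$ over any interval of length one has a uniform positive lower bound. So the $\sigma_n$ are bounded as well. After passing to a subsequence, the $\zeta_n$ converge to a solution $\zeta:[0,\sigma]\to\C$ of \eqref{LC} with
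\begin{equation}\label{bc}
\zeta(0)\in\R,\quad\zeta'(0)\in i\R,\qquad\zeta(\sigma)\in i\R,\quad\zeta'(\sigma)\in\R.
\end{equation}
We have $\sigma>0$, since $\zeta$ and $\zeta'$ do not vanish simultaneously.

Away from the finitely many zeros of $\zeta$, the limit $q=\zeta^2$ is admissible, and the $\alpha_n$ converge to an argument $\alpha\in[\pi/2,3\pi/2]$ of $z$. The function $\alpha$ is nondecreasing, and by Proposition \ref{angle} it is strictly increasing. Since $\operatorname{Re}z=\dot x-\frac72y$, we also have
\begin{equation}\label{sign}
\dot x\le0\quad\text{whenever }y=0\text{ and }q\ne0.
\end{equation}
Near a zero $s_0$ of $\zeta$ we have
\begin{equation}\label{pole}
z=\frac{2\,\zeta'(s_0)}{\overline{\zeta'(s_0)}}\cdot\frac1{s-s_0}+O(1).
\end{equation}
We show that there is no such zero.

\smallskip
\textit{Case 1. $\zeta$ has a zero in $(0,\sigma)$.} By strict monotonicity, both one-sided limits of $\alpha$ at this zero lie in the open interval $(\pi/2,3\pi/2)$. By \eqref{pole} they differ by an odd multiple of $\pi$, which is impossible.

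\smallskip
\textit{Case 2. $\zeta$ vanishes at both endpoints.} By \eqref{bc} and \eqref{pole}, $\alpha$ tends to $\pi$ at both ends. This contradicts strict monotonicity.

\smallskip
\textit{Case 3. $\zeta$ vanishes only at $0$.} By \eqref{bc}, the solution $q$ is ejected in the direction $\eps=-1$ and ends on the real axis. Proposition \ref{ejection} gives $\dot x>0$ at its first return to the axis. This contradicts \eqref{sign}.

\smallskip
\textit{Case 4. $\zeta$ vanishes only at $\sigma$.} Let $\tau$ be the time of the collision. The solution $\overline{q(\tau-t)}$ is admissible, is ejected in the direction $\eps=1$, and ends on the real axis. By \eqref{sign}, its horizontal velocity is nonnegative at every return to the axis. This again contradicts Proposition \ref{ejection}.

\smallskip
Hence $q$ is collision-free. It satisfies the boundary conditions of a direct half-orbit, and so it extends to an admissible periodic orbit. By Proposition \ref{barrier} we have $\dot\theta>-2$. This completes the proof.
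\end{proof}

\subsection{The rotating Kepler problem}
For $x_0>0$ and $v_0\in\R$, consider the solution of \eqref{eq} with $q(0)=x_0$, $\dot q(0)=iv_0$ and $\theta(0)=0$. Let $\mathcal O$ be the set of all $(\mu,c,x_0,v_0,\tau)\in\mathcal P\times\R^3$ with $x_0,\tau>0$ for which this solution exists on $[0,\tau]$ and satisfies
\[
0<r<d,\qquad\dot\theta>-2,\qquad0<\theta(\tau)<2\pi.
\]
The set $\mathcal O$ is open in $\mathcal P\times\R^3$. The direct half-orbits are precisely the zeros of the real-analytic map
\[
\Psi:\mathcal O\to\R^3,\qquad
\Psi=\big(\tfrac12v_0^2-\Omega(x_0)-c,\ \ \theta(\tau)-\pi,\ \ \dot r(\tau)\big).
\]
Since $U(d)\le U(1/2)=17/8$, we have $(\mu,-3)\in\mathcal P$ for every $\mu\in[0,1)$.

\begin{Lemma}\label{kepler}
For $(\mu,c)=(0,-3)$ the map $\Psi$ has exactly one zero, namely half of the direct circular orbit. The derivative of $\Psi$ with respect to $(x_0,v_0,\tau)$ is invertible there.
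\end{Lemma}

\begin{proof}
For these parameters the Hill's region lies in $\{r<1/2\}$. In the inertial frame, a direct half-orbit is therefore an arc of a Kepler ellipse with mean motion $n>2\sqrt2$.

Suppose that the ellipse is not a circle. Then $0$ and $\tau$ are times of apsides, so that $\tau=j\pi/n$ and $\theta(\tau)=\pm j\pi-\tau$ for an integer $j\ge1$. The condition $\theta(\tau)=\pi$ requires $j(1-1/n)=1$, which has no solution for $n>2$.

So the orbit is circular, with $\dot\theta=n-1$ and $\tau=\pi/(n-1)$. Its energy is $-1/(2r)-\sqrt r$. This increases from $-\infty$ to $-3/2$ for $r\in(0,1)$, which gives existence and uniqueness.

Now take a vector $(\delta x_0,\delta v_0,\delta\tau)$ in the kernel of the derivative. The energy equals $\frac12\dot r^2+L^2/(2r^2)-1/r-L$. Its variation at the circular orbit is $(n-1)\delta L$, and hence $\delta L=0$. The linearized radial equation then gives $\delta r=\delta x_0\cos nt$. Since $\pi<n\tau<2\pi$, the condition $\delta\dot r(\tau)=0$ implies $\delta x_0=0$. From $\delta L=0$ we get $\delta v_0=0$, and from $\dot\theta\ne0$ we get $\delta\tau=0$.
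\end{proof}

\subsection{Continuation}

\begin{proof}[Proof of Theorem A]
Given $(\mu,c)\in\mathcal P$, let $\lambda:[0,1]\to\mathcal P$ be the piecewise linear path from $(0,-3)$ via $(\mu,-3)$ to $(\mu,c)$. Set
\[
Z=\{(s,\xi)\in[0,1]\times\R^3:\ (\lambda(s),\xi)\in\mathcal O,\ \Psi(\lambda(s),\xi)=0\}.
\]
By Proposition \ref{compact}, the set $Z$ is compact. By Lemma \ref{kepler}, it has exactly one point over $s=0$. Let $Z_0$ be the connected component of this point.

We claim that $Z_0$ meets $\{s=1\}$. This is the continuation principle of Leray and Schauder \cite{LerayS}, whose short proof we recall. If the claim fails, there is a subset $Z_1\supset Z_0$ which is open and closed in $Z$ and misses $\{s=1\}$. Choose a relatively compact open neighborhood of $Z_1$ in the domain of $\Psi(\lambda(\cdot),\cdot)$ whose closure meets $Z$ only in $Z_1$. The Brouwer degree of $\Psi(\lambda(s),\cdot)$ on the slices of this neighborhood does not depend on $s$. It equals $\pm1$ for $s=0$ by Lemma \ref{kepler}, and it vanishes for $s=1$. This contradiction proves the claim.

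The set $Z$ is semianalytic, and hence locally path connected \cite{Loj}. Therefore $Z_0$ contains a path from the circular half-orbit to a point over $s=1$. Extending the half-orbits on this path by reflection, we obtain an orbit cylinder of symmetric direct periodic orbits with parameters in $\mathcal P$. It starts at the direct circular orbit and ends at an orbit of mass ratio $\mu$ and energy $c$. This completes the proof of the theorem.
\end{proof}

\end{document}
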